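\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,tcolorbox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{QUESTION}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\title[Bases for all Hilbert spaces without choice]{Quantum theory without the Axiom of Choice, but with a basis for every Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
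If the Axiom of Choice fails, some complex vector space has no basis. We show that there is no such theorem for the state spaces of quantum theory. It is consistent with ZF and Dependent Choice that the reals cannot be well-ordered, while every Hilbert space has an orthonormal basis and a well-defined dimension, and every observable is a multiplication operator. In Cohen's first model, where even countable choice fails, every Hilbert space has both an orthonormal basis and a Hamel basis. On the other hand, ZF with Dependent Choice does not even prove that every Hilbert space embeds in one with an orthonormal basis.
\end{abstract}

\maketitle

\begin{tcolorbox}
\tableofcontents
\end{tcolorbox}

\section{Introduction}

In the K\o benhavn interpretation, one describes a measurement by expanding a state in an orthonormal eigenbasis and reading off probabilities from the coefficients. Separable Hilbert spaces have orthonormal bases without any appeal to the Axiom of Choice (AC). For general Hilbert spaces the basis comes from Zorn's lemma, and Thas \cite{Thas} asked what remains of the formalism when AC is dropped.

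His discussion ends with a version of Blass's theorem \cite{Blass}: AC holds as soon as all vector spaces in one given characteristic have bases. This leads him to \emph{ineffective observables}, which cannot be measured for lack of a basis, and to the question whether the phenomenon occurs over $\C$. For bare vector spaces Guo \cite{Guo} has now given the answer: every failure of AC produces a complex vector space without a basis. For quantum theory, however, the relevant assertion is
\begin{quote}
(OB)\quad Every Hilbert space has an orthonormal basis.
\end{quote}
It is known that ZF does not prove OB. To our knowledge, it was not known whether OB implies AC. We prove that it does not, and that much more of the formalism survives. Below, DC is the Axiom of Dependent Choice.

\begin{tcolorbox}
\begin{theorem}[Main Theorem]\label{main}
If {\rm ZF} is consistent, then so is {\rm ZF + DC} $+$ ``$\R$ cannot be well-ordered,'' together with the following statements.
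\begin{itemize}
\item[(Q1)] Every Hilbert space has an orthonormal basis. Such bases can be chosen simultaneously for any family of Hilbert spaces, and every orthonormal set extends to one.
\item[(Q2)] Any two orthonormal bases of a Hilbert space have the same cardinality, and each vector has only countably many nonzero coefficients in such a basis.
\item[(Q3)] Every self-adjoint operator whose eigenvectors span a dense subspace has an orthonormal eigenbasis.
\item[(Q4)] Let $\mA$ be the unital $*$-algebra generated by a well-orderable set $\mT$ of bounded operators on a Hilbert space. Then there is a set $\Gamma$ of unit vectors such that the cyclic subspaces $\overline{\mA v}$, $v\in\Gamma$, are pairwise orthogonal and have dense span.
\end{itemize}
These four statements also hold in Cohen's first model, where countable choice fails. In that model every Hilbert space has a Hamel basis as well.
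\end{theorem}
\end{tcolorbox}

Two further results mark the limits of the theorem. Without the word ``well-orderable,'' (Q4) is equivalent to AC (Proposition \ref{sharp}). And over ZF + DC, OB yields a nonmeasurable set and a set without the Baire property (Theorem \ref{lower}). So ZF + DC + OB lies strictly between ZF + DC and ZFC.

\subsection*{Plan of the present paper}
Section \ref{disc} reviews earlier work and fixes conventions. Section \ref{models} describes the two models. Section \ref{dec} contains the central step, an orthogonal decomposition of an arbitrary Hilbert space in these models. In section \ref{eigen} we derive Theorem \ref{main} and the spectral theorem. The final section treats the two limiting results.

\section{Bases and the Axiom of Choice: mathematical discussion}\label{disc}

\subsection{Vector spaces}
Blass \cite{Blass} derived AC in ZF from the existence of bases over all fields. Fernandes, Mezabarba and Rodrigues \cite{FMR} removed the use of Foundation, and Guo \cite{Guo} showed in ZF that any single field suffices. In particular, both of our models contain complex vector spaces without a Hamel basis.

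\subsection{Hilbert spaces}
The closest earlier work shows what can go wrong.
\begin{itemize}
\item Brunner, Svozil and Baaz \cite{BSB} used Russell's socks to obtain sequentially complete inner product spaces without orthonormal bases.
\item Blackadar, Farah and Karagila \cite{BFK} developed Hilbert space theory in ZF. They showed that a Hilbert space may have no orthonormal basis, or orthonormal bases of different cardinalities.
\item Farah and Marshall-Milne \cite{FMM} showed that vectors always have countably many nonzero coefficients if and only if countable unions of finite sets are countable.
\end{itemize}

As in \cite{BFK}, a \emph{Hilbert space} is a complex inner product space in which every decreasing sequence of nonempty closed sets with diameters tending to $0$ has a common point. Under DC this is equivalent to the convergence of all Cauchy sequences, so the first part of Theorem \ref{main} holds for either definition. An \emph{orthonormal basis} is an orthonormal set with dense span. Besides Bessel's inequality, we use the following theorems of ZF \cite[\S\S 2--4]{BFK}.
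\begin{itemize}
\item[(H1)] A nonempty closed convex subset $C$ of a Hilbert space has a unique point $m$ of least norm. Consequently closed subspaces have orthogonal projections, and bounded operators have adjoints.
\item[(H2)] Two well-orderable orthonormal bases of a Hilbert space have the same cardinality.
\end{itemize}
In (H1), letting $t\downarrow 0$ in $\|m+t(z-m)\|^2\ge\|m\|^2$ gives
\begin{equation}\label{least}
\re\langle m,z\rangle\ \ge\ \|m\|^2\qquad (z\in C).
\end{equation}

\subsection{Sources of the method}
The first model is Cohen's, and its continuity lemma is due to Halpern and L\'evy \cite{HL}. The second follows Pincus \cite{Pin}, who restored DC by adding generic enumerations in $\omega_1$ stages; Holy and Schilhan \cite{HS} give a modern account. We claim no novelty for section \ref{models}, but include proofs because we use a one-step presentation of the forcing.

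The use of a point of least norm to produce an invariant vector goes back to Alaoglu and Birkhoff \cite{AB}. Our decomposition was suggested by Tsankov's classification of the unitary representations of oligomorphic groups \cite{Tsa}, by which every continuous unitary representation of $\mathrm{Aut}(\mathbb{Q},<)$ permutes an orthonormal basis. That classification is not used in the proofs.

\section{Two models}\label{models}

\subsection{The general setting}
Take $L$ as ground model and fix $\theta\in\{1,\omega_1\}$. Put $I=\theta\times\omega$, and call $\alpha$ the \emph{level} of $(\alpha,n)\in I$. For $\alpha\le\theta$ let $J_\alpha=\{0,1\}\cup(\alpha\times\omega)$. The forcing $\mathbb{P}$ consists of the finite partial functions $p$ on $I\times\omega$ such that $p(i,k)\in J_\alpha$ whenever $i$ has level $\alpha$, ordered by reverse inclusion. It is a finite support product of countable forcings, so it is ccc and preserves cardinals and cofinalities.

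Let $G$ be generic and $g=\bigcup G$. Put $c_0=0$ and $c_1=1$. For $i\in I$ define a function $c_i$ on $\omega$, by recursion on the level, through
\[
c_i(k)=c_{g(i,k)}.
\]
Finally, set
\[
A_\alpha=\{c_{(\alpha,n)}: n<\omega\},\qquad X_\alpha=\{c_j:j\in J_\alpha\},\qquad A=\bigcup_{\alpha<\theta}A_\alpha,\qquad \bA=(A_\alpha)_{\alpha<\theta}.
\]
By genericity the functions $g(i,\cdot)$ are pairwise distinct, and $g(i,\cdot)$ maps onto $J_\alpha$ if $i$ has level $\alpha$. By induction on the level, $i\mapsto c_i$ is injective. Every member of $A_\alpha$ maps $\omega$ onto $X_\alpha$.

Our model is $M=M_\theta=L(\bA)$, the least inner model of ZF having $\bA$ as an element. Thus $M_1$ is Cohen's first model.

\subsection{Definability}
From now on, \emph{definable} means definable in $M$, with $\bA$ and ordinals always allowed as parameters. There is a definable linear order of $A$: start with $0<1$, and recursively order $A_\alpha\subseteq X_\alpha^\omega$ lexicographically and place it after $X_\alpha$.

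For finite $F\subseteq A$, let $D(F)$ be the class of sets definable from the members of $F$. Anything definable from members of $D(F)$ is again in $D(F)$. Every set in $L(\bA)$ is definable from finitely many members of the transitive closure of $\{\bA\}$, and so lies in some $D(F)$. Since $F$ has a canonical enumeration, the usual theory of ordinal definability gives a definable class function $d$ with
\[
D(F)=\{d(F,\xi):\xi\in\mathrm{Ord}\}.
\]
Ordering by the least $\xi$ gives the \emph{canonical well-order} of $D(F)$, uniformly in $F$.

Call a finite set $F$ \emph{flat} if it is contained in a single $A_\alpha$. Its \emph{rank} is $\rho(F)=\omega\cdot\alpha+|F|$ if $F\neq\emptyset$, and $\rho(\emptyset)=0$. For finite $Z\subseteq A$, let $Z^{\rm top}$ be the intersection of $Z$ with the highest $A_\alpha$ that it meets, with $\emptyset^{\rm top}=\emptyset$.

\begin{observation}\label{obs}\leavevmode
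\begin{itemize}
\item[(a)] $D(Z)=D(Z^{\rm top})$.
\item[(b)] If $\bar a=(a_1,\dots,a_r)\in A_\alpha^r$ and $x\in D(Z\cup\{a_1,\dots,a_r\})$, then $x=f(\bar a)$ for some function $f\in D(Z)$ with domain $A_\alpha^r$.
\item[(c)] Let $F\ne F'$ be flat sets of equal rank. Then they lie in the same $A_\alpha$, the set $F\setminus F'$ is nonempty, and every flat subset of $(F\cap F')\cup X_\alpha$ has rank less than $\rho(F)$.
\end{itemize}
\end{observation}

\begin{proof}
For (a), a member of $A_\alpha$ enumerates $X_\alpha$. For (b), take $f(\bar b)=d(Z\cup\{b_1,\dots,b_r\},\xi)$ for a suitable $\xi$. Part (c) is immediate from the definition of $\rho$.
\end{proof}

\subsection{Continuity}
For $\bar a\in A_\alpha^r$ and $k<\omega$, put
\[
U_k(\bar a)=\{\bar b\in A_\alpha^r:\ b_n|k=a_n|k\ \text{ for } n=1,\dots,r\}.
\]
For $r\geq 1$ this set is infinite, by genericity. It is definable from the finitely many values $a_n(l)$ with $l<k$, so
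\begin{equation}\label{box}
U_k(\bar a)\in D(Z_0)\quad\text{for some finite } Z_0\subseteq A\cap X_\alpha .
\end{equation}

\begin{lemma}[Continuity]\label{cont}
Let $Z\subseteq A\cap X_{\alpha+1}$ be finite, and let $\bar a$ be a tuple of distinct members of $A_\alpha\setminus Z$. If $S\in D(Z)$ and $\bar a\in S$, then $U_k(\bar a)\subseteq S$ for some $k$.
\end{lemma}

\begin{proof}
Write $\bar a=c_{\bar\imath}$, and enumerate $Z$ as $c_{\bar\jmath}$. As $M$ is definable in $L[G]$ from $\bA$, there is a formula $\varphi$ with ordinal parameters such that $\bar b\in S$ if and only if $L[G]\models\varphi(\bar b,c_{\bar\jmath},\bA)$.

Let $\pi\in L$ be a level-preserving permutation of $I$, extended to fix $0$ and $1$. It acts as an automorphism of $\mathbb{P}$ by $(\pi p)(\pi i,k)=\pi(p(i,k))$. By induction on the level, $c_{\pi i}$ computed from $\pi G$ equals $c_i$ computed from $G$. Both generics therefore give the same $\bA$. This holds for every generic, so
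\begin{equation}\label{sym}
p\Vdash\varphi(\dot c_{\bar\imath},\dot c_{\bar\jmath},\dot\bA)\quad\Longleftrightarrow\quad \pi p\Vdash\varphi(\dot c_{\pi\bar\imath},\dot c_{\pi\bar\jmath},\dot\bA).
\end{equation}

Take $p\in G$ forcing $\Phi:=\varphi(\dot c_{\bar\imath},\dot c_{\bar\jmath},\dot\bA)$. Let $I_0$ consist of $\alpha\times\omega$ and the entries of $\bar\imath$ and $\bar\jmath$, and let $p_0=p|(I_0\times\omega)$. All indices in $I_0$ have level at most $\alpha$, so all values of $p_0$ lie in $J_\alpha\subseteq I_0\cup\{0,1\}$.

We claim that $p_0\Vdash\Phi$. Otherwise some $q\supseteq p_0$ forces $\neg\Phi$. Each level $\geq\alpha$ has infinitely many indices outside $I_0$. So there is a $\pi$ which fixes $I_0$ pointwise and sends the other indices occurring in the domain of $p$ to indices not occurring in the domain of $q$. Then $\pi p$ restricts to $p_0$ on $I_0\times\omega$, and the rest of its domain is disjoint from that of $q$. Hence $\pi p$ is compatible with $q$, although it forces $\Phi$ by \eqref{sym}. This proves the claim.

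Choose $k$ so large that the domain of $p_0$ lies in $I_0\times k$, and distinct members of $\{a_1,\dots,a_r\}\cup Z$ have distinct restrictions to $k$. Let $\bar b=c_{\bar\imath'}\in U_k(\bar a)$. Its entries are distinct and lie outside $Z$. So some $\pi$ moving only indices of level $\alpha$ sends $\bar\imath$ to $\bar\imath'$ and fixes $\bar\jmath$. This $\pi$ fixes all values of $p_0$. Moreover $g(i'_n,l)=g(i_n,l)$ for $l<k$, because $j\mapsto c_j$ is injective. Thus $\pi p_0\subseteq g$, so $\pi p_0\in G$, and \eqref{sym} gives $\bar b\in S$.
\end{proof}

\begin{lemma}[Supports]\label{supp}\leavevmode
\begin{itemize}
\item[(a)] If $F,F'\subseteq A_\alpha$ are finite and $x\in D(F)\cap D(F')$, then $x\in D((F\cap F')\cup Z_0)$ for some finite $Z_0\subseteq A\cap X_\alpha$.
\item[(b)] For each $x\in M$ there is a unique flat set $F=\supp(x)$ of least rank with $x\in D(F)$.
\item[(c)] $M$ has a definable linear order. In particular, every member of a finite set in $D(F)$ is itself in $D(F)$.
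\end{itemize}
\end{lemma}

\begin{proof}
For (a) we may assume that $F\not\subseteq F'$. Let $\bar a$ list $F\setminus F'$, and write $x=f(\bar a)$ with $f\in D(F\cap F')$. The set $\{\bar b:f(\bar b)=x\}$ is in $D(F')$, so it contains some $U_k(\bar a)$. Then $x$ is the only value of $f$ on $U_k(\bar a)$, and \eqref{box} applies.

Part (b) follows from (a) and Observation \ref{obs}(a),(c). For (c), send $x$ to the pair consisting of $\supp(x)$ and the least $\xi$ with $d(\supp(x),\xi)=x$. This is a definable injection into $[A]^{<\omega}\times\mathrm{Ord}$, which has a definable linear order.
\end{proof}

\subsection{How much choice is left}

\begin{proposition}\label{choice}
In $M_1$, the infinite set of reals $A_0$ has no countably infinite subset. In $M_{\omega_1}$, {\rm DC} holds and $\R$ cannot be well-ordered.
\end{proposition}

\begin{proof}
Since $U_k(a)$ is infinite, Lemma \ref{cont} applied to $S=\{a\}$ shows that
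\begin{equation}\label{new}
A_\alpha\cap D(Z)\subseteq Z\qquad\text{for all finite } Z\subseteq A\cap X_{\alpha+1}.
\end{equation}
All terms of a sequence in $D(Z)$ lie in $D(Z)$, so the first assertion follows.

Now let $\theta=\omega_1$. Each $a\in A_\alpha$ is definable from a real which codes the sets $a^{-1}(0)$, $a^{-1}(1)$ and
\[
\{(m,k,n):\ a(m)\in A\ \text{ and }\ a(m)(k)=a(n)\}.
\]
Indeed, as $a$ maps onto $X_\alpha$, these data determine each $a(m)$ by well-founded recursion. A well-order of $\R$ in $D(Z)$ would put every real, and hence every member of $A$, into $D(Z)$. This contradicts \eqref{new} for large $\alpha$.

For DC, let $R\in M$ be a relation on a set $Y$ such that every point has an $R$-successor, and let $y_0\in Y$. In $L[G]$ choose an $R$-chain $(y_n)_{n<\omega}$ and finite sets $F_n$ with $y_n\in D(F_n)$. As $\omega_1$ is preserved, all $F_n$ lie in one $X_\alpha$ with $\alpha<\omega_1$. Pick $a\in A_\alpha$. Then all $y_n$ lie in $Y\cap D(\{a\})$, which is well-orderable in $M$. The tree of finite $R$-chains from $y_0$ in this set is also well-orderable in $M$. If it had no infinite branch in $M$, it would have an ordinal rank function in $M$, and hence no infinite branch in $L[G]$. So $M$ contains an infinite $R$-chain from $y_0$.
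\end{proof}

\section{The Decomposition Principle}\label{dec}

We work in $M$, for either value of $\theta$. Fix a flat set $E$ and a Hilbert space $\mH$ which, with its operations and inner product, lies in $D(E)$. Let $\gamma$ be such that $E\subseteq A_\gamma$, with $\gamma=0$ if $E=\emptyset$. Let $\mS$ be the set of all finite $F$ with $F\subseteq A_\alpha\setminus E$ for some $\alpha\ge\gamma$. For $F\in\mS$ put
\[
\mH_F=\mH\cap D(E\cup F).
\]
This is a vector space over $\mathbb{Q}(\mathrm{i})$ with a canonical well-order. For finite $Z\subseteq A$, the set $F=(E\cup Z)^{\rm top}\setminus E$ satisfies
\begin{equation}\label{reduce}
F\in\mS,\qquad F\subseteq Z,\qquad D(E\cup Z)=D(E\cup F),
\end{equation}
by Observation \ref{obs}(a). In particular, the sets $\mH_F$ cover $\mH$.

For each ordinal $\xi$, let $K_\xi$ be the closed span of all $\mH_F$ with $\rho(F)<\xi$. Then $K_\xi$ and its orthogonal projection lie in $D(E)$. Define
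\[
N_F=\mH_F\cap K_{\rho(F)}^{\perp},\qquad W_F=\overline{\operatorname{span}}\,N_F .
\]
The set $\mS$ cannot be well-ordered, so we cannot orthogonalize the spaces $W_F$ one after another. The point of the next theorem is that they are orthogonal already.

\begin{tcolorbox}
\begin{theorem}[Decomposition Principle]\label{DP}
The subspaces $W_F$, $F\in\mS$, are pairwise orthogonal and have dense span in $\mH$. Each of them is invariant under every bounded operator on $\mH$ that lies in $D(E)$.
\end{theorem}
\end{tcolorbox}

\begin{proof}
\emph{Density.} Let $W$ be the closed span of all $W_F$. We show that $\mH_F\subseteq W$ by induction on $\rho(F)$. Let $x\in\mH_F$, and let $P$ be the projection onto $K_{\rho(F)}$. Since $P\in D(E)$, we have $x-Px\in N_F$. By induction $Px\in W$, so $x\in W$.

\emph{Invariance.} If $T\in D(E)$ is bounded, then also $T^*\in D(E)$. Both operators preserve every $\mH_F$, and hence every $K_\xi$. So $T$ preserves $K_\xi^\perp$, and therefore $N_F$ and $W_F$.

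\emph{Orthogonality.} If $\rho(F')<\rho(F)$, then $N_{F'}\subseteq K_{\rho(F)}$, which is orthogonal to $N_F$. So let $F\neq F'$ have equal rank. They lie in the same $A_\alpha$, with $\alpha\geq\gamma$. Suppose that $x\in N_F$ and $y\in N_{F'}$ are not orthogonal. After multiplying $y$ by an element of $\mathbb{Q}(\mathrm{i})$, we may assume that $\re\langle y,x\rangle\ge1$.

Let $\bar a\in A_\alpha^r$ list $F\setminus F'$. By Observation \ref{obs}(b), $x=f(\bar a)$ for a function $f\in D(E\cup(F\cap F'))$. The set
\[
S=\{\bar b\in A_\alpha^r:\ f(\bar b)\in\mH\ \text{ and }\ \re\langle y,f(\bar b)\rangle\ge1\}
\]
lies in $D(E\cup F')$ and contains $\bar a$. The set $E\cup F'$ is contained in $X_{\alpha+1}$ and contains no entry of $\bar a$. So Lemma \ref{cont} gives a $k$ with $U:=U_k(\bar a)\subseteq S$.

Let $C$ be the closed convex hull of $f[U]$, and let $m$ be its point of least norm. We have $\re\langle y,z\rangle\geq1$ for all $z\in C$, so $m\ne0$. Since $x\in C$, inequality \eqref{least} gives
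\begin{equation}\label{pos}
\re\langle m,x\rangle\ \geq\ \|m\|^2\ >\ 0.
\end{equation}
But $m$ is definable from $\mH$, $f$ and $U$. By \eqref{box}, it lies in $D(E\cup(F\cap F')\cup Z_0)$ for some finite $Z_0\subseteq A\cap X_\alpha$. By \eqref{reduce}, $m\in\mH_{F''}$ for some $F''\in\mS$ contained in $(F\cap F')\cup Z_0$. Observation \ref{obs}(c) gives $\rho(F'')<\rho(F)$. Hence $m\in K_{\rho(F)}$, so $m$ is orthogonal to $x$. This contradicts \eqref{pos}.
\end{proof}

\section{Eigenbases, dimension and probabilities}\label{eigen}

We now prove (Q1)--(Q4) in both models, and the existence of Hamel bases in $M_1$. With Proposition \ref{choice}, this proves Theorem \ref{main}.

\subsection{Cyclic subspaces: (Q4)}
Choose a flat $E$ such that $\mH$ and an enumeration of $\mT$ by an ordinal lie in $D(E)$. Then each member of $\mT$ and its adjoint lie in $D(E)$, so each $W_F$ is $\mA$-invariant.

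Fix $F$, and list $N_F$ as $(x_\xi)$ in its canonical well-order. Recursively, let $Y_\xi$ be the closed span of the spaces $\mA v_\eta$ with $\eta<\xi$, and let $v_\xi$ be the projection of $x_\xi$ onto $Y_\xi^\perp$. By induction $Y_\xi\subseteq W_F$ and $v_\xi\in W_F$. Since $\mA$ is a $*$-algebra preserving $Y_\xi$, it preserves $Y_\xi^\perp$. The spaces $\overline{\mA v_\xi}$ are therefore pairwise orthogonal. Their closed span contains every $x_\xi$, so it equals $W_F$.

Let $\Gamma_F$ consist of the normalizations of the nonzero $v_\xi$. The construction is uniform in $F$, so $\Gamma=\bigcup_{F\in\mS}\Gamma_F$ is a set of $M$. By Theorem \ref{DP} it is as required. \qed

\subsection{Orthonormal bases and eigenbases: (Q1) and (Q3)}
Apply the previous construction with $\mT=\emptyset$ and $E=\supp(\mH)$. The cyclic subspaces are lines, so $\Gamma$ is an orthonormal basis $B(\mH)$. No choice has been made, so $\mH\mapsto B(\mH)$ is a definable class function. This gives simultaneous bases for any family. An orthonormal set $O$ extends to the basis $O\cup B(O^\perp)$.

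The eigenspaces of a self-adjoint operator $T$ are closed and pairwise orthogonal. If they have dense span, then $\bigcup_{\lambda\in\R}B(\ker(T-\lambda))$ is an orthonormal eigenbasis. \qed

\subsection{Dimension: (Q2)}
Let $B$ be an orthonormal basis of $\mH$, and let $x\in\mH$. By Bessel's inequality, each of the sets
\[
\{b\in B:\ |\langle b,x\rangle|\ge1/n\}\qquad(n\geq1)
\]
is finite. The linear order of Lemma \ref{supp}(c) enumerates all these sets at once, so their union is countable.

Let $B'$ be a second orthonormal basis, and choose a flat $E$ with $\mH,B,B'\in D(E)$. If $x\in\mH_F$, the finite sets above lie in $D(E\cup F)$. By Lemma \ref{supp}(c),
\begin{equation}\label{coef}
b\in B,\quad x\in\mH_F,\quad\langle b,x\rangle\ne0\qquad\Longrightarrow\qquad b\in\mH_F .
\end{equation}
Given $b\in B$, take $F\in\mS$ of least rank with $b\in\mH_F$. By \eqref{coef}, $b$ is orthogonal to $K_{\rho(F)}$, so $b\in N_F$. It follows from Theorem \ref{DP} that the sets $B\cap N_F$ partition $B$, and that $B\cap N_F$ is an orthonormal basis of $W_F$. The same holds for $B'$.

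Let $\eta_F$ and $\eta_F'$ be the order types of $B\cap N_F$ and $B'\cap N_F$ in the canonical well-order. They have the same cardinality in $M$ by (H2). They then have the same cardinality in $L$, because $L$ and $L[G]$ have the same cardinals. The $<_L$-least bijection $\eta_F\to\eta_F'$ gives a bijection $B\cap N_F\to B'\cap N_F$, uniformly in $F$. The union of these maps is a bijection $B\to B'$. \qed

\subsection{Observables with arbitrary spectrum}

\begin{corollary}[Spectral theorem]
In $M_{\omega_1}$, every self-adjoint operator on a Hilbert space is unitarily equivalent to multiplication by the real variable on a direct sum $\bigoplus_{v\in\Gamma}L^2(\R,\mu_v)$, where the $\mu_v$ are Borel probability measures.
\end{corollary}

\begin{proof}
Apply (Q4) to the Cayley transform of the operator. Each $\overline{\mA v}$ is separable and reduces the operator. The spectral theorem with a cyclic vector, whose standard proof works under DC, gives a measure $\mu_v$ and a unitary map $\overline{\mA v}\to L^2(\R,\mu_v)$ which sends $v$ to $1$ and turns the operator into multiplication by the variable. Both are unique, so their direct sum can be formed without choice.
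\end{proof}

\begin{remark}{\rm
The pathologies considered in \cite{Thas} are missing eigenbases, bases of different cardinalities, and states with uncountably many nonzero amplitudes. For orthonormal bases of complex Hilbert spaces, none of them follows from the failure of AC.}
\end{remark}

\subsection{Hamel bases in Cohen's model}
Beriashvili, Schindler, Wu and Yu \cite{BSWY} proved that $M_1$ contains a basis of $\R$ over $\mathbb{Q}$. We adapt their strategy, using (Q1) to reduce an arbitrary Hilbert space to countably many coordinates at a time.

Let $\theta=1$, so that $\rho(F)=|F|$. By Lemma \ref{supp}(a), $D(Z)\cap D(Z')=D(Z\cap Z')$. Also, the reals of $D(Z)$ are exactly those of $L[Z]$, the extension of $L$ by the members of $Z$. Indeed $L[Z]\subseteq D(Z)$. Conversely, by the claim in the proof of Lemma \ref{cont}, a true statement about $Z$, $\bA$ and ordinals is forced by a finite part of the reals in $Z$, so its truth can be decided in $L[Z]$.

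We use the following standard facts about Cohen forcing \cite{BJ}.
\begin{itemize}
\item[(F1)] Let $\bar z\in(2^\omega)^s$ be Cohen generic over an inner model $N$ of ZFC. Every point of $\ell^2$ in $N[\bar z]$ is the value at $\bar z$ of a Borel function coded in $N$. Every Borel set coded in $N$ which contains $\bar z$ is nonmeager.
\item[(F2)] In an extension of $L$ by finitely many Cohen reals, every nonmeager Borel subset of $(2^\omega)^s$ contains a point of $L$.
\end{itemize}

\begin{theorem}
In $M_1$, every Hilbert space has a Hamel basis over $\C$.
\end{theorem}

\begin{proof}
Take an orthonormal basis $B$ of $\mH$ and a finite $E$ with $\mH,B\in D(E)$. Put $B_F=B\cap\mH_F$. Let $V_n$ be the algebraic complex span of all $\mH_F$ with $|F|<n$. Call $x\in\mH_F$ \emph{new at $F$} if it is not in the span of $V_{|F|}$ and the canonically earlier members of $\mH_F$. By induction on $|F|$ and on the canonical well-order, the new vectors span $\mH$. We show that they are independent, as a family indexed by the pairs $(F,x)$.

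Suppose there is a nontrivial relation. Take $F$ of largest size occurring in it, and the last vector $x$ occurring with this $F$. Then
\begin{equation}\label{rel}
x\in\operatorname{span}(x_1,\dots,x_m,y_1,\dots,y_n),
\end{equation}
where the $x_j\in\mH_F$ precede $x$, and $y_l\in\mH_{F_l}$ with $F_l':=F\cap F_l\subsetneq F$. We will replace each $y_l$ by a vector of $\mH_{F'_l}\subseteq V_{|F|}$, which contradicts that $x$ is new at $F$.

First project onto the closed span of $B_F$. By \eqref{coef} this fixes $x$ and the $x_j$. It keeps exactly the coefficients of $y_l$ on $B_F\cap B_{F_l}=B_{F'_l}$, so the image of $y_l$ is still in $\mH_{F_l}$. We may therefore assume that all nonzero coefficients of $y_l$ lie on $B_{F_l'}$.

The set $B_{F'_l}$ is canonically well-ordered. By the ccc, every countable set of ordinals in $L[G]$ is contained in a set of $L$ that is countable in $L$. Hence the nonzero coefficients of $y_l$ lie on the range of an injection $\nu_l:n_l\to B_{F'_l}$, with $n_l\le\omega$ and $\nu_l\in D(E\cup F_l')$. The coefficient sequence of $y_l$ along $\nu_l$ then belongs to $L[E\cup F_l]$.

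Let $\bar z\in(2^\omega)^s$ list $(\bigcup_lF_l)\setminus F$. It is Cohen generic over $L[E\cup F]$. By (F1), the coefficient sequence of $y_l$ equals $\phi_l(\bar z)$ for a Borel map $\phi_l:(2^\omega)^s\to\ell^2(n_l)$ coded in $L[E\cup F_l']$. Let $y_l(\bar w)$ be the vector with coefficients $\phi_l(\bar w)$ along $\nu_l$ and zero elsewhere. Put
\[
R=\{\bar w\in(2^\omega)^s:\ x\in\operatorname{span}(x_1,\dots,x_m,y_1(\bar w),\dots,y_n(\bar w))\}.
\]
The basis vectors involved here form a countable set with an enumeration in $D(E\cup F)$. In these coordinates $x$, the $x_j$ and the $\nu_l$ are coded by reals of $L[E\cup F]$. Condition \eqref{rel} is $F_\sigma$ in $(y_1,\dots,y_n)$, since bounding the scalars makes it closed. So $R$ is a Borel set coded in $L[E\cup F]$.

As $\bar z\in R$, the set $R$ is nonmeager by (F1). By (F2) it contains some $\bar w\in L$. Then $\phi_l(\bar w)\in L[E\cup F'_l]$, so $y_l(\bar w)\in\mH_{F_l'}$ for each $l$. These are the required replacements.
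\end{proof}

\section{What remains of Blass's Theorem}

\subsection{Arbitrary sets of observables}
The following elementary fact shows that the restriction in (Q4) cannot be removed.

\begin{proposition}\label{sharp}
In {\rm ZF}, statement {\rm (Q4)} for arbitrary sets $\mT$ of bounded operators is equivalent to {\rm AC}.
\end{proposition}

\begin{proof}
AC gives the statement by Zorn's lemma. Conversely, let $(Y_j)$ be a family of disjoint nonempty sets. On $\ell^2(\bigcup_jY_j)$, let $\mT$ consist of the operators $|x\rangle\langle y|$ with $x$ and $y$ in the same $Y_j$. Take $\Gamma$ as in (Q4).

If $v$ does not vanish on $Y_j$, then $\overline{\mA v}\supseteq\ell^2(Y_j)$. If it does vanish there, then $\overline{\mA v}\perp\ell^2(Y_j)$. So exactly one $v\in\Gamma$ does not vanish on $Y_j$. The points where $|v|$ attains its maximum on $Y_j$ form a nonempty finite subset of $Y_j$. This proves the Axiom of Multiple Choice, which implies AC in ZF \cite[Theorem 9.1]{Jech}.
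\end{proof}

\subsection{A state space which needs more than Dependent Choice}
For $x,y\in2^\omega$, write $x\sim y$ if they differ in finitely many places, and in that case put $\delta(x,y)=\sum_n(y_n-x_n)$. Consider the functions $f:2^\omega\to\C$ with
\[
f(y)=e^{\mathrm{i}\delta(x,y)}f(x)\qquad\text{whenever }x\sim y.
\]
For two such functions, $\bar f f'$ is constant on each $\sim$-class. Let $\mH_*$ consist of those $f$ for which the sum of $|f|^2$ over the set of classes is finite. The inner product is the sum of $\bar ff'$ over the classes. Thus $\mH_*$ is a Hilbert direct sum of one-dimensional spaces, one for each class.

\begin{tcolorbox}
\begin{theorem}[ZF + DC]\label{lower}
Suppose there is an injective linear map $\iota:\mH_*\to\ell^2(Y)$ for some set $Y$; for instance, suppose $\mH_*$ has an orthonormal basis. Then $2^\omega$ has a subset which is not measurable for the fair coin measure, and a subset without the Baire property.
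\end{theorem}
\end{tcolorbox}

\begin{proof}
Define $u_x\in\mH_*$ by $u_x(y)=e^{\mathrm{i}\delta(x,y)}$ for $y\sim x$, and $u_x(y)=0$ otherwise. For $x\sim y$ we have $u_x=e^{\mathrm{i}\delta(x,y)}u_y$. Let $Y_x$ be the nonempty finite set on which $|\iota u_x|$ attains its maximum. It depends only on the class of $x$. Put
\[
h(x)=\prod_{t\in Y_x}(\iota u_x)(t)\ \neq\ 0 .
\]
Then $h(x)=e^{\mathrm{i}|Y_x|\delta(x,y)}h(y)$ whenever $x\sim y$. Hence $h$ is invariant under finite permutations of the coordinates. If $\tau$ flips the first coordinate, then $h(\tau x)\ne h(x)$ for every $x$, because $e^{\mathrm{i}n}\neq1$ for nonzero integers $n$.

Suppose all subsets of $2^\omega$ are measurable. By the Hewitt--Savage law \cite{HeSa}, a set invariant under finite permutations of the coordinates has measure $0$ or $1$. Applied to the preimages of rational discs, this makes $h$ constant almost everywhere. Since $\tau$ preserves the measure, $h(\tau x)=h(x)$ for some $x$, a contradiction.

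For category, note that any nonempty open set can be moved by a finite permutation of the coordinates so as to meet any other. By the topological zero-one law \cite[Theorem 8.46]{Kec}, an invariant set with the Baire property is therefore meager or comeager. If all sets had the Baire property, $h$ would be constant on a comeager set. As $\tau$ is a homeomorphism, the same contradiction follows.
\end{proof}

Shelah \cite{She} proved that if ZF is consistent, then so is ZF + DC + ``every set of reals has the Baire property.'' With Theorems \ref{main} and \ref{lower}, this gives the following.

\begin{corollary}
If {\rm ZF} is consistent, then {\rm ZF + DC} does not prove {\rm OB}, and {\rm ZF + DC + OB} does not prove {\rm AC}. Moreover, {\rm ZF + DC} does not prove that every Hilbert space embeds in one with an orthonormal basis.
\end{corollary}

The last sentence answers negatively the embedding question raised in \cite{BFK} and repeated in \cite{FMM}. We leave two questions open; the first comes from \cite{FMM}.

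\begin{question}
Does {\rm OB} imply that countable unions of finite sets are countable?
\end{question}

\begin{question}
Is {\rm OB} consistent with the failure of {\rm AC} together with dependent choice of length $\kappa$, for uncountable $\kappa$?
\end{question}

\end{document}
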